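\documentclass[a4paper,10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\nabb}{\nabla\mkern-13mu/\,}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\De}{\Delta}
\newcommand{\om}{\omega}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\ep}{\epsilon}
\newcommand{\pr}{\partial}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\NN}{\mathcal N}
\newcommand{\PP}{\mathcal P}
\newcommand{\TT}{\mathcal T}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\Ed}{E_{\rm deg}}
\allowdisplaybreaks

\title{\textbf{Morawetz estimates and decay for waves on extremal Kerr spacetime without symmetry}}
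\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove energy boundedness and integrated local energy decay for general solutions of $\square_g\psi=0$ on Kerr backgrounds in the closed range $|a|\le M$. The constants are independent of $a$, and only the initial energy appears on the right hand side. For $|a|=M$ this removes the axisymmetry assumption from the Morawetz estimates of Aretakis and Giorgi--Wan. The initial energy must be non-degenerate at the horizon in place of the degenerate energy used there: we show that with the latter the estimates fail. We also prove that waves on extremal Kerr with smooth compactly supported data are bounded and decay like $\tau^{-1/2+\eta}$ on bounded regions, including the event horizon.
\end{abstract}

\section{Introduction}

Solutions of the wave equation
\begin{equation}\label{wave}
\square_g\psi=0
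\end{equation}
on a Kerr black hole are well understood when $|a|<M$. In the extremal case $|a|=M$ the redshift effect disappears, and trapping and superradiance meet at the event horizon. Aretakis \cite{Ar12} proved boundedness and decay for \emph{axisymmetric} solutions, which are not superradiant, and Giorgi--Wan \cite{GW} derived the underlying Morawetz estimate in physical space. The non-axisymmetric case was singled out in \cite{DRSR} as the fundamental remaining problem for scalar waves on black holes. It is the subject of this paper.

We use the horizon-regular coordinates $(\tau,r,\theta,\varphi)$ of Section \ref{sec:kerr}, with $T=\pr_\tau$, $Z=\pr_\varphi$ and $\De=r^2-2Mr+a^2$. The slices $\Sigma_\tau=\{\tau=\text{const},\ r\ge r_+\}$ are spacelike. Set $|\nabb\psi|=r^{-1}|\nabla_{\Sp}\psi|$ and $|\pr\psi|^2=|T\psi|^2+|\pr_r\psi|^2+|\nabb\psi|^2$. The non-degenerate and degenerate energies are
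\[
E[\psi](\tau)=\int_{\Sigma_\tau}|\pr\psi|^2,\qquad
\Ed[\psi](\tau)=\int_{\Sigma_\tau}|T\psi|^2+\frac{\De}{r^2}|\pr_r\psi|^2+|\nabb\psi|^2 ,
\]
with measure $r^2dr\,d\Sp$. We also need the vectorfields
\[
X=\De\pr_r+2MrT+aZ,\qquad \mathcal S=\TT\,T-(r-M)aZ,\qquad\text{where }\ \TT=r^3-3Mr^2+a^2r+Ma^2 .
\]
Here $X$ is $\De$ times the Boyer--Lindquist radial derivative, and $\mathcal S$ records the degeneracy at trapping. Throughout, the support of compactly supported data may meet the horizon.

\begin{theorem}\label{main}
Let $|a|\le M$, $R\ge6M$ and $0<\eta<1$. Let $\psi$ solve \eqref{wave} with smooth compactly supported data on $\Sigma_0$. Then
\begin{equation}\label{bdd}
\sup_{\tau\ge0}\Ed[\psi](\tau)\le C\,E[\psi](0),
\end{equation}
and, with all integrals taken over $\tau\ge0$,
\begin{equation}\label{mor}
\sup_{r_+\le\rho\le R}\int_{r=\rho}\big(|X\psi|^2+\De|\psi|^2\big)
+\int_{r_++\eta M\le r\le R}|\mathcal S\psi|^2
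+\int_{r\ge5M}\frac1{r^{1+\eta}}\Big(|\pr\psi|^2+\frac{|\psi|^2}{r^2}\Big)\le C\,E[\psi](0).
\end{equation}
The constant $C$ depends only on $M$, $R$ and $\eta$.
\end{theorem}

The estimates extend by density to data of finite energy. The term $\rho=r_+$ is the flux through the event horizon. For axisymmetric $\psi$ we have $\mathcal S\psi=\TT\,T\psi$, which for $|a|=M$ degenerates on the effective photon sphere $r=(1+\sqrt2)M$, as in \cite{GW}.

\begin{theorem}\label{decay}
Let $|a|=M$ and let $\psi$ solve \eqref{wave} with smooth compactly supported data on $\Sigma_0$. Then $\psi$ is bounded on $\{\tau\ge0,\ r\ge M\}$. For all $R>M$ and $\eta>0$, it is square integrable on $\{\tau\ge0,\ M\le r\le R\}$, and
\[
\sup_{\Sigma_\tau\cap\{M\le r\le R\}}|\psi|\le C(\psi,R,\eta)\,(1+\tau)^{-\frac12+\eta}.
\]
\end{theorem}

Two different energies appear in Theorem \ref{main}, whereas \cite{Ar12,GW} have $\Ed[\psi](0)$ on the right. Outside axisymmetry neither energy can be used on both sides.

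\begin{proposition}\label{sharp}
Let $|a|=M$. As $\tau\geq 0$ varies and $\psi$ ranges over the nonzero solutions with smooth compactly supported data, each of the ratios
\[
\frac{E[\psi](\tau)}{E[\psi](0)},\qquad \frac{\Ed[\psi](\tau)}{\Ed[\psi](0)},\qquad \frac1{\Ed[\psi](0)}\int_{\tau\ge0,\ 5M\le r\le6M}|\pr\psi|^2
\]
is unbounded.
\end{proposition}

\subsection{Previous works}

The sub-extremal problem was solved by Dafermos--Rodnianski--Shlapentokh-Rothman \cite{DRSR}, with constants that are not controlled as $|a|\to M$. Their proof uses the redshift, the separation of superradiance from trapping, and the mode stability of Whiting \cite{Wh} in the quantitative form of Shlapentokh-Rothman \cite{SR}. See \cite{HK,HK2,PV} for recent approaches. We use \cite{DRSR} only qualitatively, to justify a Fourier transform.

On extremal Kerr, the axisymmetric theory is due to Aretakis \cite{Ar12}, who also discovered the horizon instability \cite{Ar15}. The current of \cite{GW} adapts a construction of Stogin. Without symmetry classical currents cannot suffice \cite{Al}, and unlike \cite{GW} we separate variables. Teixeira da Costa \cite{TdC} proved mode stability for $|a|=M$.

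The closest results are the following.
\begin{itemize}
\item Gajic \cite{Ga23} obtained integrated estimates, sharp tails and instabilities for \emph{finitely many} azimuthal modes on extremal Kerr, \emph{assuming} integrability in time. Up to $\eta$, the rate in Theorem \ref{decay} is the rate $\tau^{-1/2}$ that he finds on the horizon.
\item Gajic \cite{Ga26} proved unconditional estimates for charged fields on near-extremal Reissner--Nordstr\"om. He announces there a treatment of fixed azimuthal modes on extremal Kerr, and lists their infinite sum as open. We follow his strategy of proving estimates uniformly in the surface gravity and then passing to the limit.
\item Fang--Giorgi--Wan \cite{FGW} proved boundedness and decay without symmetry on extremal Kerr--Newman spacetimes with $|a|\ll M$.
\end{itemize}
We do not obtain late-time asymptotics, nor the optimal horizon weight for the initial energy.

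The sign mechanism of Lemma \ref{mono} is that of Hintz's proof of mode stability on sub-extremal Kerr--de Sitter \cite{Hi}: the two boundary conditions force opposite signs on $\re(\bar uu')$ at an interior point. We obtain these signs from a convexity criterion in the spirit of Hartman \cite{Ha}, and turn them into a bound that is uniform in $a$ and in all frequencies. The multipliers of Lemma \ref{weighted} are fixed-frequency forms of the $r^p$ multiplier of \cite{DR} and of its analogue at a degenerate horizon \cite{AAG}.

\subsection{Overview of the result}

We work with $|a|<M$ and keep all constants uniform. The proof has four steps.
\begin{enumerate}
\item At each frequency, the solution is bounded by its source and by its fluxes through the horizon and null infinity (Proposition \ref{local}).
\item The total flux is given by a conservation law, in which only the superradiant part of the horizon flux has the wrong sign. We bound this part directly (Proposition \ref{super}). Superradiant frequencies can be almost trapped, but the region where this happens lies behind a potential barrier as seen from the horizon.
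\item That bound loses a logarithm at the superradiant threshold. The loss disappears after integration in frequency, because the part of the source near the horizon is compactly supported in time.
\item Boundedness of the energy follows from the flux bounds by duality.
\end{enumerate}

Sections \ref{sec:kerr} and \ref{sec:prelim} contain the geometry and the preliminaries. Section \ref{sec:freq} gives the estimates at fixed frequency. Theorem \ref{main} is proved in Section \ref{sec:proof}, Theorem \ref{decay} in Section \ref{sec:decay}, and Proposition \ref{sharp} in Appendix \ref{app}.

\section{Kerr spacetime}\label{sec:kerr}

\subsection{The manifold and the metric}

By scaling and reflection we take $M=1$ and $0\le a\le1$. Put
\[
\ep=\sqrt{1-a^2},\qquad r_+=1+\ep,\qquad x=r-1,\qquad z=r-r_+,\qquad\text{so that}\quad \De=x^2-\ep^2=z(z+2\ep).
\]
Let $(v,r,\theta,\varphi)$ be ingoing Eddington--Finkelstein coordinates and $\tau=v-r$. With $|q|^2=r^2+a^2\cos^2\theta$, the operator $\PP=|q|^2\square_g$ reads, in the coordinates $(\tau,r,\theta,\varphi)$,
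\[
\PP=\pr_r\De\pr_r+4r\,\pr_rT+2T+2a\,\pr_rZ-(r^2+a^2+2r)T^2+\mathcal O,\qquad \mathcal O=\Delta_{\Sp}+a^2\sin^2\theta\,T^2 .
\]
It commutes with $T$, $Z$ and $\mathcal O$. For $r\ge1/2$ its coefficients depend smoothly on $a\in[0,1]$ and the level sets of $\tau$ are uniformly spacelike. Energy estimates over bounded time intervals are therefore uniform in $a$.

\subsection{The Killing vectorfields}

Let $\mathcal Q$ be the energy-momentum tensor of $\psi$ and $n$ the future unit normal to $\Sigma_\tau$. For a vectorfield $N$, write $E^{(N)}=\int_{\Sigma_\tau}\mathcal Q(N,n)$. Fix a cutoff $0\le\chi_0(r)\le1$, equal to $1$ for $r\le5$ and to $0$ for $r\ge6$, and define
\[
N_1=T+\chi_0\frac{a}{r^2+a^2}Z,\qquad N_2=T+\chi_0\frac a{r_+^2+a^2}Z .
\]
Both equal the null generator on the horizon, so their fluxes through it are non-negative. The vectorfield $N_1$ is timelike for $r>r_+$, and $N_2$ is Killing outside $\{5\le r\le6\}$.

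For $r\le5$ we have $2(r^2+a^2)N_1=L+\De\underline L$, where $L$ and $\underline L=T-\pr_r$ are principal null vectors regular at the horizon. Hence
\[
\mathcal Q(N_1,n)\sim|L\psi|^2+\De|\underline L\psi|^2+|\pr_\theta\psi|^2+\big|a\sin\theta\,T\psi+\tfrac1{\sin\theta}Z\psi\big|^2
\]
there, and so $E^{(N_1)}\sim\Ed$. Next, $N_2-N_1=O(z)Z$ is supported in $r\le6$, and $\mathcal Q(Z,n)=\re(Z\psi\,\overline{n\psi})$. Since $z^2\le\De$, Cauchy--Schwarz gives
\begin{equation}\label{N2}
\Ed[\psi](\tau)\le C E^{(N_2)}[\psi](\tau)+C\int_{\Sigma_\tau\cap\{r\le6\}}|Z\psi|^2 .
\end{equation}
Finally, for a solution the current of $T+b(r)Z$ has divergence $|q|^{-2}b'\re(Z\psi\,\overline{X\psi})$. Applying this to $N_1$ and using Gr\"onwall's inequality, we get
\begin{equation}\label{N1}
\Ed[\psi](\tau')\le C\Ed[\psi](\tau)\qquad\text{for }\tau\le\tau'\le\tau+1 .
\end{equation}

\section{Preliminaries}\label{sec:prelim}

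Until further notice $a<1$. Implicit constants may depend on $R$ and $\eta$, but never on $a$ or on the frequencies.

\subsection{The wave equation}

The \emph{forward solution} of $\PP\psi=\FF$ is the one that vanishes for $\tau$ very negative. We use two known results.

\begin{itemize}
\item[(K1)] \cite[Sections 3 and 5]{DRSR}. Let $a<1$ and $\FF\in C_c^\infty(\mathbb R\times[r_+,\infty)\times\Sp)$. The forward solution and all its derivatives are square integrable on $\mathbb R\times[r_+,R]\times\Sp$ for every $R$. For almost every time frequency, its separated components are outgoing at infinity.
\item[(K2)] \cite{MT}; see also \cite[Theorem 2.1]{TT}. Let $\tilde g$ be a stationary metric on $\mathbb R^{1+3}$ such that $\langle r\rangle^{j+1/2}|\nabla^j(\tilde g-g_{\rm Mink})|$ is uniformly sufficiently small for $j\le2$. Then
\[
\sup_{\tau\ge0}E[w](\tau)+\int_{\tau\ge0}\langle r\rangle^{-1-\eta}\big(|\pr w|^2+\langle r\rangle^{-2}|w|^2\big)\les E[w](0)+\int_{\tau\ge0}\langle r\rangle^{1+\eta}|\square_{\tilde g}w|^2 .
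\]
\end{itemize}

\subsection{The separated equation}

For $\om\in\mathbb R$ and $m\in\mathbb Z$, let $S_{m\ell}$ be the orthonormal eigenfunctions, with eigenvalues $\la$, of
\[
\mathcal A_\om=-\frac1{\sin\theta}\pr_\theta\sin\theta\,\pr_\theta+\Big(\frac m{\sin\theta}-a\om\sin\theta\Big)^2 .
\]
Put $\si^2=1+\la+\om^2$. Then
\begin{equation}\label{lambda}
\la\ge(|m|-a|\om|)_+^2,\qquad\text{and hence}\quad |m|\les\si .
\end{equation}
Define
\[
K=(r^2+a^2)\om-am,\qquad K_+=K(r_+)=2r_+\om-am,\qquad U=\frac{K^2}\De-\la,\qquad V=\De U .
\]
We write $'=\pr_r$ and $D=\De\pr_r$, and let $\Theta$ be a primitive of $K/\De$.

Let $\psi_{m\ell}(\om,r)$ be the coefficient of $e^{-i\om\tau+im\varphi}S_{m\ell}$ in a solution as in (K1). Set $u=e^{i(\om r-\Theta)}\psi_{m\ell}$, and define $F$ from $\FF$ in the same way. Then $Du$ corresponds to $X\psi$, and Carter's separation gives
\begin{equation}\label{ode}
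(\De u')'+Uu=F,\qquad\text{that is,}\qquad D^2u+Vu=\De F .
\end{equation}
We discard the null set where $\om K_+=0$. By complex conjugation we may assume $\om>0$ in all estimates at fixed frequency. The frequency is \emph{superradiant} if $\om K_+<0$.

The functions $\phi=e^{i\Theta}u$ and $\Phi=re^{-i\Theta}u$ satisfy
\begin{align}
(\De\phi')'-2iK\phi'&=(\la+iK')\phi+e^{i\Theta}F,\label{in}\\
\De\Phi''+\Big(2iK+2-\frac{2a^2}r\Big)\Phi'&=(\la+b)\Phi+re^{-i\Theta}F,\qquad b=\frac2r\Big(1-\frac{a^2}r+ia^2\om-iam\Big).\label{out}
\end{align}
Let $\|\cdot\|$ be the norm of $L^2((r_+,\infty),dr)$. We call a smooth solution of \eqref{ode} \emph{admissible} if $\|F\|<\infty$, $\phi$ is smooth up to $r_+$, and $r\Phi'$ is square integrable near infinity. We then set $A_H=\phi(r_+)$ and $A_I=\Phi(\infty)$. Boundary terms at infinity are evaluated along a sequence on which $r\Phi'\to0$. By (K1), the components of a forward solution are admissible for almost every $\om$.

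We denote by $u_H$ the homogeneous solution with $\phi$ smooth and $\phi(r_+)=1$. We denote by $u_I$ the homogeneous solution with $\Phi(\infty)=1$ and $\Phi'=O(r^{-2})$.

The current $J=\im(\bar uDu)$ satisfies $J'=\im(\bar uF)$, $J(r_+)=-K_+|A_H|^2$ and $J(\infty)=\om|A_I|^2$. Therefore
\begin{equation}\label{flux}
\om|A_I|^2+K_+|A_H|^2=\int_{r_+}^\infty\im(\bar uF)\,dr .
\end{equation}
Our estimates are expressed in terms of
\[
\BB=\si|\om||A_I|^2+\si|K_+||A_H|^2+\|F\|^2 .
\]

\subsection{Preliminary computations}

A direct computation gives
\begin{equation}\label{shape}
U'=\frac{2xKG}{\De^2},\qquad K=K_++\om z(z+2r_+),\qquad G:=\frac{\om\TT+amx}{x}=-K_++\om\Big(\De+\frac{2\ep z}{z+\ep}\Big).
\end{equation}
Note that $-ixG$ is the symbol of $\mathcal S$. Both $K$ and $G$ are increasing, and they have opposite values at $r_+$. So $KG$ has a single zero $r_0=r_++z_0$. It is negative for $r<r_0$, and positive and increasing for $r>r_0$. If $K_+<0$ then $K(r_0)=0$. If $K_+>0$ then $G(r_0)=0$, and so $\om z_0^2\le K_+$.

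Let $[r_1,r_2]=\{U\le0\}$, with $r_1=r_2=r_0$ if this set is empty. Then $V\ge0$ outside $[r_1,r_2]$, and $V'=\De'U+\De U'>0$ for $r>r_2$. If $K_+<0$, then $V'=2KK'-\la\De'<0$ for $r<r_0$.

\begin{lemma}\label{uni}
Let $w_{yy}+Ww=H$ on $[\alpha,\beta]$, with $W$ real. Suppose that for some $y_1\le y_2$ in $[\alpha,\beta]$ we have $W\ge0\ge W_y$ on $(\alpha,y_1)$, $W\le0$ on $(y_1,y_2)$, and $W,W_y\ge0$ on $(y_2,\beta)$. Then, with $e^2=|w_y|^2+W_+|w|^2$,
\[
\sup|w_y|\le\max\{e(\alpha),e(\beta)\}+3\|H\|_{L^1}.
\]
\end{lemma}

\begin{proof}
On the outer intervals $(e^2)_y=W_y|w|^2+2\re(H\bar w_y)$. Hence $e\le e(\alpha)+\|H\|_{L^1}$ on the first, and $e\le e(\beta)+\|H\|_{L^1}$ on the last.

On $[y_1,y_2]$ we may assume that $w$ is real, by multiplying by a constant phase and taking real parts. Let $p=w_y-\int_{y_1}^yH$, so that $p_y=|W|w$. Let $\kappa=\max_i|w_y(y_i)|+\|H\|_{L^1}$. On a component of $\{p>\kappa\}$ the function $w$ is increasing, so $p_y$ can change sign only from negative to positive. This is impossible, because $p=\kappa$ at both endpoints. Thus $p\le\kappa$, and likewise $p\ge-\kappa$.
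\end{proof}

We write $\Lambda(t)=\log(2+1/t)$ and $\NN(r)=\De^{-1/2}\big(|Du|^2+(K^2+x^2)|u|^2\big)$.

\begin{lemma}\label{throat}
If $u$ solves \eqref{ode} and $r_+<\alpha\le r\le\beta\les1$, then
\[
z|u(r)|^2\les\Lambda(z)^2\big(\NN(\alpha)+\NN(\beta)+\Lambda(\alpha-r_+)\|F\|^2\big).
\]
\end{lemma}

\begin{proof}
Let $w=\De^{1/4}u$ and $dy=\De^{-1/2}dr$. Then $w_y=\De^{-1/4}(Du+xu/2)$ and
\[
w_{yy}+Ww=\De^{1/4}F,\qquad W=U-\frac14+\frac{\ep^2}{4\De},\qquad W'=\frac{2x}{\De^2}\Big(KG-\frac{\ep^2}4\Big).
\]
So $W$ first decreases and then increases, and Lemma \ref{uni} applies. We have $e^2+|w|^2\les\NN$. The $y$-length of $[r,\beta]$ is $O(\Lambda(z))$, so the source has $L^1(dy)$ norm $O(\Lambda(\alpha-r_+)^{1/2}\|F\|)$. Integrating $w_y$ from $\beta$ and using $z\le\De^{1/2}$ gives the claim.
\end{proof}

\section{Morawetz estimates at fixed frequency}\label{sec:freq}

In this section $u$ is admissible, unless stated otherwise.

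\subsection{The two frequency regimes}

\begin{lemma}\label{weighted}
There are absolute constants $C_0$ and $R_0$ such that
\begin{align}
z\De|\phi'(r)|^2+\int_{r_+}^r z^2|\phi'|^2+(1+\la)|u|^2&\le C_0\Big((1+\la)r|u(r)|^2+\om^2r^2\int_{r_+}^r|u|^2+\|F\|^2\Big),\label{H}\\
\int_r^\infty|\Phi'|^2+(1+\la)|u|^2&\le C_0\Big((1+\la)r|u(r)|^2+\frac{\si^2}{r^2}\int_r^\infty|u|^2+\|F\|^2\Big),\label{I}
\end{align}
the first for all $r>r_+$ and the second for $r\ge R_0$.
\end{lemma}

\begin{proof}
Multiply \eqref{in} by $2z\bar\phi'$ and take real parts. Since $z\De'-\De=z^2$,
\[
\big(z\De|\phi'|^2-\la z|\phi|^2\big)'+z^2|\phi'|^2+\la|\phi|^2=2z\re\big((iK'\phi+e^{i\Theta}F)\bar\phi'\big).
\]
Integrate, recall that $K'=2r\om$, and use Cauchy--Schwarz and the Hardy inequality $\int_{r_+}^r|\phi|^2\le2z|\phi(r)|^2+4\int_{r_+}^rz^2|\phi'|^2$. This gives \eqref{H}.

Multiplying \eqref{out} by $2\bar\Phi'/r$ gives
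\[
-\Big(\frac\De r|\Phi'|^2-\frac\la r|\Phi|^2\Big)'+\big(1+O(r^{-1})\big)|\Phi'|^2+\la|u|^2=O\Big(\frac\si r|u|+|F|\Big)|\Phi'| .
\]
Now \eqref{I} follows in the same way from $\int_r^\infty|u|^2\le2r|u(r)|^2+4\int_r^\infty|\Phi'|^2$.
\end{proof}

We split the frequencies using a large absolute constant $N$, which is fixed in the next proof:
\[
\text{regime I: }\ 1+\la\ge N\om^2,\qquad\qquad\text{regime II: }\ 1+\la<N\om^2 .
\]
In regime II we have $\si\sim|\om|\ges1$.

\begin{proposition}\label{regimes}
In regime I,
\begin{equation}\label{regI}
\si^2\|u\|^2+\BB\les\|F\|^2 .
\end{equation}
In regime II there is an absolute constant $R_1$ such that
\begin{equation}\label{regII}
r^{-2}|Du|^2+\si^2r^2|u|^2\les\om^2|A_I|^2+\|F\|^2\qquad\text{for }r\ge R_1 .
\end{equation}
In both regimes there is a radius $\bar r$, with $R+1\le\bar r\les1$, at which $|Du|^2+\si^2|u|^2\les\BB$.
\end{proposition}

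\begin{proof}
Enlarge $R_0$ so that $R_0^2\ge4C_0$. Let $R_2>R_0$ and $N=2C_0R_2^2$. In regime I, and for $R_0\le r\le R_2$, the middle terms on the right of \eqref{H} and \eqref{I} can be absorbed. Adding the two estimates, we obtain
\[
\|u\|^2\le C_1r|u(r)|^2+C_1\si^{-2}\|F\|^2,
\]
with $C_1$ independent of $R_2$. Integrate this against $dr/r$ over $[R_0,R_2]$, and choose $\log(R_2/R_0)=2C_1$. The result is $\si\|u\|\les\|F\|$.

Pick $\bar r\in[R+1,R+2]$ with $|u(\bar r)|\le\|u\|$. By \eqref{H}, $|Du(\bar r)|\les\|F\|$. Therefore $|J|\le|J(\bar r)|+\|u\|\|F\|\les\si^{-1}\|F\|^2$ everywhere, which proves \eqref{regI}.

In regime II let $w=\De^{1/2}u$. Then $w''+\tilde Uw=\De^{-1/2}F$, where
\[
\tilde U=\De^{-2}(V+\ep^2)=\om^2\big(1+O(r^{-1})\big),\qquad \tilde U'=O(\om^2r^{-2}).
\]
For large $r$, the quantity $e^2=|w'|^2+\tilde U|w|^2$ satisfies $|e'|\les r^{-2}e+r^{-1}|F|$, and $e(\infty)^2=2\om^2|A_I|^2$. Gr\"onwall's inequality gives \eqref{regII}. Any fixed $\bar r\ge\max\{R_1,R+1\}$ will do.
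\end{proof}

\subsection{Control of the solution by its fluxes}

\begin{proposition}\label{local}
For all frequencies,
\[
\sup_{r_+<r\le R}\big(|Du|^2+\De|u|^2\big)+\int_{r_++\eta}^R(xG)^2|u|^2+\si^2\int_5^R|u|^2\les\BB .
\]
\end{proposition}

\begin{proof}
\emph{Step 1: the supremum.} We apply Lemma \ref{uni} to \eqref{ode} in the variable $s$ with $ds=dr/\De$. Thus $e^2=|Du|^2+V_+|u|^2$, and the source has $L^1(ds)$ norm $O(\|F\|)$ on $(r_+,\bar r]$. We know that $e(\bar r)^2\les\BB$ and $e(r_+)^2=2K_+^2|A_H|^2\les\BB$. If $K_+<0$, the lemma applies on $[\alpha,\bar r]$ with $\alpha\downarrow r_+$, and gives $|Du|^2\les\BB$.

Suppose $K_+>0$. For $r\le r_1$ the function $V/K^2=1-\la\De/K^2$ is non-increasing, so
\[
\Big(\frac{e^2}{K^2}\Big)'=-\frac{2K'}{K^3}|Du|^2+\Big(\frac V{K^2}\Big)'|u|^2+\frac{2\re(F\overline{Du})}{K^2}\le\frac{2|F|e}{K^2}.
\]
Hence $e\le K\big(\sqrt2|A_H|+\int_{r_+}^r|F|/K\big)$. For $r\le\min\{r_1,\bar r\}$ we have $\om z^2\le K_+$, so $K^2\les K_+^2+\om K_+$. Moreover
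\[
\int_{r_+}^rK^{-2}\les\min\{K_+^{-2},(\om K_+)^{-1}\}.
\]
Thus $e^2\les\BB$ for these $r$. If $r_1<\bar r$, Lemma \ref{uni} covers the remaining interval $[r_1,\bar r]$.

In both cases, integrating $u'=Du/\De$ from $\bar r$ and using $\int_r^\infty\De^{-1}\le\De(r)^{-1/2}$ gives $\De|u|^2\les\BB$ on $(r_+,\bar r]$.

\emph{Step 2: the integrals.} In regime I they are bounded by \eqref{regI}, so consider regime II. For real $f,h$ with compact support in $(r_+,\bar r)$, multiplication of \eqref{ode} by $2f\bar u'+h\bar u$ gives
\[
\int(f'\De-f\De'+h\De)|u'|^2+\Big(fU'+(f'-h)U-\frac12(\De h')'\Big)|u|^2=-\int\re\big(F(2f\bar u'+h\bar u)\big).
\]
Let $\chi\ge0$ be a cutoff supported in $(r_++\eta/2,R+1)$ and equal to $1$ on $[r_++\eta,R]$. Take $f=\chi U'/\om^2$ and $h=f'-\chi U/\om^2$. These are bounded together with their derivatives, so Step 1 gives
\[
\int_{r_++\eta}^R\om^{-2}(U^2+U'^2)|u|^2\les\BB .
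\]

We claim that $\om^2G^2\les U^2+U'^2$ on this interval. Where $|K|\ge c\om$, this follows from \eqref{shape}. Where $|K|<c\om$, with $c$ small, we have $m-a\om\ge\om/2$. Then $-U\ges\om^2$ by \eqref{lambda}, and the claim follows since $|G|\les\om$.

It remains to show that $U^2+U'^2\ges\om^4$ on $[5,R]$. The parameters $(a,m/\om,\la/\om^2)$ lie in a compact set on which \eqref{lambda} holds, so it is enough to exclude $U=U'=0$. At such a point $G=0$ by the claim. Then $K=2r\om\De/x$ and $\sqrt\la=K/\sqrt\De\le2r\om$. By \eqref{lambda},
\[
\om\TT=a|m|x\le(r-1)(2r+1)\om<2r^2\om .
\]
This contradicts $\TT\ge r^2(r-3)\ge2r^2$.
\end{proof}

\subsection{The superradiant flux}

In this subsection $\om>0>K_+$. Then $m>2\om$, so $\la\ge\om^2$ by \eqref{lambda}, and $r_1<r_0<r_2$.

\begin{lemma}\label{mono}
We have $\re(\bar u_HDu_H)\ge0$ on $(r_+,r_2]$, and $\re(\bar u_IDu_I)\le0$ on $[r_1,\infty)$.
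\end{lemma}

\begin{proof}
Let $u$ be a homogeneous solution. Then $D\re(\bar uDu)=|Du|^2-V|u|^2$, so $\re(\bar uDu)$ is non-decreasing on $[r_1,r_2]$. It is therefore enough to treat $u_H$ on $(r_+,r_1)$ and $u_I$ on $(r_2,\infty)$.

On these intervals put $f=V^{-1/2}$ and $B=Du-i\sqrt Vu$. We have $f|B|^2=f|Du|^2+f^{-1}|u|^2-2J$ with $J$ constant. Hence $D(f|B|^2)=Df\,(|Du|^2-V|u|^2)$, and
\begin{equation}\label{current}
D\Big(\re(\bar uDu)-\frac f{Df}|B|^2\Big)=\frac{fD^2f}{(Df)^2}|B|^2 .
\end{equation}

We show that $D^2f\ge0$ on both intervals. On $(r_+,r_1)$,
\[
Df=\frac{\De K'}{K^2}\Big(1-\frac{\la\De}{K^2}\Big)^{-3/2}+\frac{\la\De\De'}{2V^{3/2}} .
\]
This is positive and increasing, because $K^2$ and $V$ decrease. On $(r_2,\infty)$ write $f=\gamma/\sqrt\De$, where
\[
\gamma=(P^2-\la)^{-1/2},\qquad P=\frac K{\sqrt\De}=\om\sqrt\De+2\om\sqrt{\frac z{z+2\ep}}+\frac{K_+}{\sqrt\De}.
\]
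Each of the three terms of $P$ is concave in $r$, the last because $K_+<0$. The function $p\mapsto(p^2-\la)^{-1/2}$ is convex and decreasing for $p>\sqrt\la$, so $\gamma$ is convex. Thus $(Df)'=\sqrt\De\,\gamma''-(\sqrt\De)''\gamma\ge0$. On this interval $Df<0$.

So the current in \eqref{current} is non-decreasing. For $u_H$, as $r\to r_+$, we have $B=O(z)$, $\re(\bar uDu)=O(z)$ and $f/Df=O(1/z)$. The current tends to $0$, and hence $\re(\bar uDu)\ge f|B|^2/Df\ge0$. For $u_I$, as $r\to\infty$, we have $B=O(1)$, while $\re(\bar uDu)$ and $f/Df$ are $O(1/r)$. The current tends to $0$, and hence $\re(\bar uDu)\le f|B|^2/Df\le0$.
\end{proof}

\begin{proposition}\label{super}
For superradiant frequencies,
\[
\si|K_+||A_H|^2\les\Lambda(|K_+|)^3\|F\|^2 .
\]
If $F$ is supported in $r\ge5$, the factor $\Lambda(|K_+|)^3$ can be omitted.
\end{proposition}

\begin{proof}
By \eqref{regI} we may assume that we are in regime II. Then $\la\sim\om^2\ges1$ and $z_0\sim|K_+|/\om\les1$. Put $d=z_0+\ep$ and $r_3=r_0+\delta d$, where $\delta>0$ is a small absolute constant. We take $\bar r>r_3$. On $[r_0,r_3]$ we have $0\le K\les\om(r-r_0)$, $\De'\ge2d$ and $\De\ge2d(r-r_0)$. Hence, for $\delta$ small,
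\begin{equation}\label{barrier}
V\le-\tfrac12\la\De,\qquad V'\le-\tfrac12\la\De'\qquad\text{on }[r_0,r_3].
\end{equation}

\emph{Step 1: the barrier.} The function $p=|u_H|$ satisfies $D^2p\ge-Vp$. By Lemma \ref{mono}, $Dp\ge0$ and $p\ge1$ up to $r_3$. On the right half of $[r_0,r_3]$ we have $\De\sim d^2$, so $-V\ge\kappa^2$ with $\kappa\sim\om d$. This half has $s$-length $l\sim1/d$. Since $D(Dp/p)\ge\kappa^2-(Dp/p)^2$, we find at $r_3$ that
\[
p\ge\cosh\kappa l\ges e^{c\om},\qquad Dp/p\ge\kappa\tanh\kappa l\ges\om d .
\]
Let $\zeta_H=Du_H/u_H$ and $\zeta_I=Du_I/u_I$ at $r_3$. Then $\re\zeta_H\ges\om d$ and $\im\zeta_H=|K_+|/p^2\les\om d$, while $\re\zeta_I\le0$ by Lemma \ref{mono}. It follows that
\[
|\zeta_H-\zeta_I|\ges\om d+|\zeta_H|+|\zeta_I| .
\]
In particular, there is a multiple $Y$ of $u_I$ with $YDu_H-u_HDY=1$. It satisfies
\begin{equation}\label{Y}
\om d|Y(r_3)|+|DY(r_3)|\les e^{-c\om},\qquad 0<J_Y:=\im(\bar YDY)\les\frac{e^{-2c\om}}{\om d}.
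\end{equation}
Integrating $(YDu-uDY)'=YF$ gives $A_H=-\int YF\,dr$. So it suffices to bound $\om|K_+|\int|Y|^2$.

\emph{Step 2: the region $r\le r_3$.} Write $Y=c_1u_H+c_2\bar u_H$. The normalization of $Y$ gives $2|K_+c_2|=1$, and $J_Y=|K_+|(|c_1|^2-|c_2|^2)$. Since $|K_+|\les\om d$, the quantity $Q=|DY|^2+V|Y|^2$ satisfies
\[
Q(r_+)=2K_+^2(|c_1|^2+|c_2|^2)=1+2|K_+|J_Y\les1 .
\]
By \eqref{Y} we also have $|Q(r_3)|\les1$.

Next, $-V'\ges\om|K_+|$ on $(r_+,r_3]$. Indeed, for $z\le z_0/2$ we have $-V'\ge2|K|K'\ges\om|K_+|$. For $z\ge z_0/2$ we have $-V'\ge\la\De'/2\ges\om^2z_0$, using \eqref{barrier} beyond $r_0$. Since $Q'=V'|Y|^2$, we conclude that
\[
\om|K_+|\int_{r_+}^{r_3}|Y|^2\les1 .
\]

\emph{Step 3: the region $r\ge r_3$.} The amplitude of $Y$ at infinity satisfies $\om^2|A_I|^2=\om J_Y$. The proof of \eqref{regII} uses only the behaviour at infinity, so it applies to $Y$. Together with \eqref{Y}, it gives $\NN(r_3)+\NN(\bar r)\les e^{-2c\om}/d$ for $Y$. By Lemma \ref{throat} and \eqref{regII},
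\[
\om|K_+||Y|^2\les\om^2e^{-2c\om}\frac{\Lambda(z)^2}z\quad\text{on }[r_3,\bar r],\qquad
\om|K_+||Y|^2\les\frac1{r^2}\quad\text{on }[\bar r,\infty).
\]
The integral over $r\ge\max\{5,r_3\}$ is $O(1)$. Since $r_3-r_+\ges d\ges|K_+|/\om$, the integral over $r\ge r_3$ is $O(\Lambda(|K_+|)^3)$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{sec:proof}

\subsection{The inhomogeneous estimate}

Spacetime $L^2$ norms and pairings refer to the measure $d\tau\,dr\,d\Sp$. We consider smooth compactly supported sources $\FF$, supported in $r\le R$, of two types. A source of \emph{type A} is supported in a time interval of length one. A source of \emph{type B} is supported in $r\ge5$.

\begin{proposition}\label{inhom}
Let $a<1$ and let $\FF$ be of type A or B. The forward solution of $\PP\psi=\FF$ satisfies
\begin{align}
\sup_{r_+\le\rho\le R}\int_{r=\rho}\big(|X\psi|^2+\De|\psi|^2\big)+\int_{r_++\eta\le r\le R}|\mathcal S\psi|^2+\int_{5\le r\le R}|\pr\psi|^2&\les\|\FF\|_{L^2}^2,\label{inh1}\\
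\sup_{\tau_1}\int_{\tau_1\le\tau\le\tau_1+1,\ r\le R}|Z\psi|^2&\les\|\FF\|_{L^2}^2 .\label{inh2}
\end{align}
\end{proposition}

\begin{proof}
Write $\int\!\sum$ for integration in $\om$ and summation in $m$ and $\ell$. We first show that
\begin{equation}\label{srsum}
\int\!\sum_{\om K_+<0}\si|K_+||A_H|^2\les\|\FF\|_{L^2}^2 .
\end{equation}
For type B this is immediate from Proposition \ref{super}. For type A, let $\FF_m$ be the $m$-th azimuthal mode. Cauchy--Schwarz in $\tau$ gives $\sum_\ell\|F\|^2\les\|\FF_m\|_{L^2}^2$ for every $\om$. Also, $\Lambda(|K_+|)^3$ is bounded where $|K_+|\ge1$, and its integral over $\{\om:|K_+|\le1\}$ is bounded uniformly in $m$. This proves \eqref{srsum}.

Multiply \eqref{flux} by $\om$ and sum. The right hand side and the horizon term converge absolutely by (K1). Plancherel's theorem and \eqref{srsum} give
\[
\int\!\sum\om^2|A_I|^2+|\om K_+||A_H|^2\les\|\FF\|_{L^2}^2+|\langle\FF,T\psi\rangle| .
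\]
We use \eqref{regI} in regime I and $\si\sim|\om|$ in regime II. It follows that $\int\!\sum\BB$ is finite and satisfies the same bound.

For type A, the energy estimate over a unit time interval gives $|\langle\FF,T\psi\rangle|\les\|\FF\|_{L^2}^2$. For type B, Proposition \ref{local} gives $|\langle\FF,T\psi\rangle|\les\|\FF\|_{L^2}(\int\!\sum\BB)^{1/2}$. In both cases
\begin{equation}\label{Bsum}
\int\!\sum\BB\les\|\FF\|_{L^2}^2 .
\end{equation}
Now \eqref{inh1} follows from Proposition \ref{local} and Plancherel's theorem. For the angular derivatives we use that $\int_{\Sp}|\nabla_{\Sp}\cdot|^2$ is bounded by the $\si^2$-weighted sum of the squared coefficients.

We prove \eqref{inh2} by duality. Let $\tilde\FF$ be of type A and supported in $\tau_1\le\tau\le\tau_1+1$, and let $\tilde\psi$ be its forward solution. At each frequency, Green's identity reads
\[
\int\big(F\bar{\tilde u}-u\bar{\tilde F}\big)dr=2i\om A_I\bar{\tilde A}_I+2iK_+A_H\bar{\tilde A}_H .
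\]
Multiply by $m$ and sum. Since $|m|\les\si$, the bound \eqref{Bsum} for both solutions gives
\[
|\langle Z\psi,\tilde\FF\rangle|\les|\langle\FF,Z\tilde\psi\rangle|+\|\FF\|_{L^2}\|\tilde\FF\|_{L^2}.
\]
If $\FF$ is of type B, the first term is $O(\|\FF\|_{L^2}\|\tilde\FF\|_{L^2})$ by \eqref{inh1} for $\tilde\psi$. Suppose that $\FF$ is supported in $\tau_0\le\tau\le\tau_0+1$. If $\tau_1\ge\tau_0+1$, the first term vanishes by causality. If $\tau_1<\tau_0+1$, then \eqref{inh2} follows directly from the energy estimate on $[\tau_0,\tau_0+2]$.
\end{proof}

\subsection{The Morawetz estimate}

Let $a<1$ and let $\psi$ be as in Theorem \ref{main}. Extend the data smoothly to $r\ge1/2$, with comparable energy. Solving backwards extends $\psi$ to $\{\tau\ge-\tau_0,\ r\ge r_+\}$, for a small absolute constant $\tau_0>0$. Let $\beta(\tau)$ be a smooth function equal to $0$ for $\tau\le-\tau_0$ and to $1$ for $\tau\ge0$.

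Regard $(r,\theta,\varphi)$ as polar coordinates on $\mathbb R^3$. Then $g-g_{\rm Mink}$ is a symbol of order $-1$, uniformly in $a$. By cutting it off we obtain, for a large $R_3\ge R$, a metric $\tilde g$ that satisfies the hypothesis of (K2) and equals $g$ for $r\ge R_3$. Let $\chi_1(r)$ vanish for $r\le R_3$ and equal $1$ for $r\ge R_3+1$.

Let $w$ solve $\square_{\tilde g}w=0$ with the data of $\chi_1\psi$ on $\tau=0$. By Hardy's inequality $E[w](0)\les E[\psi](0)$. The function $\psi_1=\beta(\psi-\chi_1w)$ is the forward solution of
\[
\PP\psi_1=[\PP,\beta](\psi-\chi_1w)-\beta[\PP,\chi_1]w .
\]
The data of $\psi-\chi_1w$ are supported in $r\le R_3+1$. By finite speed of propagation, the first source is of type A, with $R$ replaced by a larger constant. The second is of type B once it is cut off after an arbitrarily late time, and this cutoff does not affect the solution before that time. Both sources have squared $L^2$ norm $O(E[\psi](0))$: the first by the energy estimate in bounded time, the second by (K2).

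So \eqref{inh1} and \eqref{inh2} hold for $\psi_1$, with right hand side $E[\psi](0)$. For $\tau\ge0$ we have $\psi=\psi_1+\chi_1w$, and $\chi_1=0$ for $r\le R$. Together with (K2) for $w$, this proves \eqref{mor} with the last integral restricted to $r\le R_3+1$. Finally, we apply (K2) to $\chi_1\psi$, whose source $[\square_g,\chi_1]\psi$ is now controlled. This completes the proof of \eqref{mor} for $a<1$.

\subsection{Boundedness of the energy}

The current of $N_2$ has non-negative horizon flux, and its divergence is supported in $5\le r\le6$. So \eqref{mor} gives $E^{(N_2)}[\psi](\tau)\le CE[\psi](0)$. By \eqref{N2} and \eqref{inh2},
\[
\int_{\tau_1}^{\tau_1+1}\Ed[\psi](\tau)\,d\tau\les E[\psi](0)\qquad\text{for all }\tau_1\ge0 .
\]
Now \eqref{bdd} follows from \eqref{N1}.

\subsection{The extremal limit}\label{sec:limit}

Fix smooth compactly supported data on $\{\tau=0,\ r\ge1\}$. For every $a\le1$ we have $\De(1)=-\ep^2\le0$. So $\{r=1\}$ is a spacelike or null outflow boundary, and the data determine a solution $\psi_a$ on $\{\tau\ge0,\ r\ge1\}$. The coefficients of $\PP$ are smooth in $a$. By energy estimates, $\psi_a$ converges to the extremal solution in $C^\infty$ on compact sets as $a\to1$. The constants above do not depend on $a$, so Fatou's lemma gives \eqref{bdd} and \eqref{mor} for $a=1$. This proves Theorem \ref{main}. \qed

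\section{Pointwise decay}\label{sec:decay}

We return to $a<1$ and assume that $R\ge R_0+1$. Put $\nu=\min\{1,|\om|,|K_+|\}$. Below, $\si^C$ denotes a fixed power of $\si$, and $\eta>0$ is small.

\subsection{Estimates near the thresholds}

\begin{lemma}\label{res}
Let $u$ be admissible and $\ep\le|K_+|$. Then
\begin{equation}\label{res1}
\|u\|+\nu^{1/2}\sup_{r\le R}|u|\les\si^C\nu^{-\eta}\|F\| .
\end{equation}
If moreover $F$ is supported in $r\le R$, then
\begin{equation}\label{res2}
\|\phi'\|_{L^2(r_+,R)}+\|r\Phi'\|_{L^2(R,\infty)}\les\si^C\nu^{-1-\eta}\|e^{i\Theta}F\|_{C^1}.
\end{equation}
\end{lemma}

\begin{proof}
\emph{Proof of \eqref{res1}.} Let $z_1=c|K_+|/\si^2$, with $c$ small, and $\Lambda_1=\Lambda(z_1)$. For $z\le z_1$ we have $|K|\sim|K_+|$, $x\les|K_+|$, $V\sim K_+^2$ and $|V'|\les K_+^2/z_1$. Gr\"onwall's inequality for $|Du|^2+V|u|^2$ gives, on this interval,
\[
|Du|^2+K_+^2|u|^2\les K_+^2|A_H|^2+z_1\|F\|^2\les|K_+|\BB .
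\]
In particular $\NN(r_++z_1)\les\si^2\BB$. Since $\NN(\bar r)\les\BB$, Lemma \ref{throat} yields
\[
(z+z_1)|u|^2\les\si^2\Lambda_1^3\BB\quad\text{for }r\le\bar r .
\]
Together with Proposition \ref{regimes}, this gives $\|u\|^2\les\si^2\Lambda_1^4\BB$. By \eqref{flux} and Proposition \ref{super}, $\BB\les\si\|u\|\|F\|+\Lambda_1^3\|F\|^2$. Hence $\BB\les\si^4\Lambda_1^4\|F\|^2$, and \eqref{res1} follows.

\emph{Proof of \eqref{res2} near the horizon.} Let $k$ be the right hand side of \eqref{in}, so that $(e^{-2i\Theta}\De\phi')'=e^{-2i\Theta}k$. Integrate from $r_+$, and integrate by parts using $e^{-2i\Theta}=\frac{i\De}{2K}(e^{-2i\Theta})'$. For $z\le z_1$, with suprema over that interval,
\[
\De|\phi'|\le\Big|\frac{\De k}{2K}\Big|+\int_{r_+}^r\Big|\Big(\frac{\De k}{2K}\Big)'\Big|\les\frac\De{|K_+|}\big(\sup|k|+z_1\sup|k'|\big).
\]
The term $\si^2|\phi'|$ in the bound for $k'$ is absorbed because $c$ is small. Thus
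\[
\sup|\phi'|\les|K_+|^{-1}\big(\si^2\sup|u|+\|e^{i\Theta}F\|_{C^1}\big).
\]
By \eqref{res1}, this gives the required $L^2$ bound on $z\le z_1$. For $z\ge z_1$ we use $\|z\phi'\|_{L^2(r_+,R)}\les\si\|u\|+\|F\|$, which is \eqref{H} at a suitable $r\in[R,R+1]$.

\emph{Proof of \eqref{res2} near infinity.} For $r\ge R$, equation \eqref{out} reads
\[
(e^{2i\Theta}r^{-2}\De\Phi')'=e^{2i\Theta}r^{-2}(\la+b)\Phi .
\]
Let $C_2$ be large, and choose $\rho\in[C_2\si^2/\om,\,2C_2\si^2/\om]$ with $\rho|u(\rho)|^2\les\|u\|^2$. For $r\ge\rho$ we have $K/\De\sim\om$ and $|(K/\De)'|\les\om/r$. The same integration by parts, now from infinity, gives
\[
\sup_{r\ge\rho}r^2|\Phi'|\les\frac{\si^2}\om\Big(|\Phi(\rho)|+\int_\rho^\infty|\Phi'|\Big)\le\frac{\si^2}\om|\Phi(\rho)|+\frac1{C_2}\sup_{r\ge\rho}r^2|\Phi'| .
\]
The supremum is finite, since $u$ is a multiple of $u_I$ here. Absorbing it, we obtain $\|r\Phi'\|_{L^2(\rho,\infty)}\les\rho\|u\|$. On $[R,\rho]$ we use $\|\Phi'\|_{L^2(R,\infty)}\les\si\|u\|+\|F\|$, which is \eqref{I} at a suitable $r\in[R-1,R]$. Since $\rho\les\si^2/\nu$, the result follows from \eqref{res1}.
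\end{proof}

\subsection{Proof of Theorem \ref{decay}}

Let $\psi$ be as in the theorem. After multiplication by a cutoff in $0\le\tau\le1$, it is the forward solution on extremal Kerr with a source $\FF$ of type A. Enlarge $R$ so that $\FF$ is supported in $r<R$. For $a<1$ let $\psi_a$ be the forward solution with the same source. As in Section \ref{sec:limit}, $\psi_a\to\psi$ smoothly on compact sets. Constants may now depend on $\FF$.

Let $\chi(r)$ equal $1$ for $r\le R$ and $-1$ for $r\ge R+1$. For each $m$ put
\[
\Psi(\om,r,\theta)=\exp\Big(-i\int_R^r(1-\chi)\frac K\De\Big)\sum_\ell\phi\,S_{m\ell}.
\]
For $r\le R$, this is the Fourier transform of the $m$-th mode of $\psi_a$ with respect to $v=\tau+r$. For $r\ge R+1$, its components are $\Phi/r$ up to a constant phase. It solves
\[
L_\om\Psi=e^{i\om r}\hat\FF_m,\qquad L_\om=\pr_r\De\pr_r-2i\chi K\pr_r-i(\chi K)'+(1-\chi^2)\frac{K^2}\De-\mathcal A_\om .
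\]

We write $\les_*$ for a bound that holds in every Sobolev norm on $\Sp$, with an extra factor $C_j(1+|\om|+|m|)^{-j}$ for every $j$. Up to powers of $1+|\om|+|m|$, weights in $\si$ are equivalent to angular derivatives. Since $\FF$ is smooth, Lemma \ref{res} gives
\begin{equation}\label{Psi}
\|\Psi\|+\nu^{1/2}\sup_{r\le R}|\Psi|+\nu\|r\pr_r(r\Psi)\|\les_*\nu^{-\eta}\qquad\text{if }|K_+|\ge\ep .
\end{equation}

Let $\ep\le h\le1/10$ and $\nu(\om)\ge10h$, so that $\nu(\om+h)\ge\nu(\om)/2$. We have
\[
L_{\om+h}-L_\om=h\Big(-2i\chi\,\frac{r^2+a^2}{r}\,\pr_r\circ r+O(1+|\om|+|m|)\Big),
\]
where the last term is multiplication by a function that is smooth on $\Sp$ and bounded uniformly in $r$. By \eqref{Psi}, the difference $\delta\Psi=\Psi(\om+h)-\Psi(\om)$ therefore satisfies $\|L_\om\delta\Psi\|\les_*h\nu^{-1-\eta}$. Its components in the basis $S_{m\ell}$ of frequency $\om$ correspond to admissible solutions of \eqref{ode}, again by \eqref{Psi}. Now \eqref{res1} gives
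\begin{equation}\label{diff}
\sup_{r\le R}|\delta\Psi|\les_*h\,\nu^{-3/2-2\eta}.
\end{equation}

Fix $r\in(1,R]$ and a large $v$. Put $h=\pi/v$, and take $a$ so close to $1$ that $\ep\le h$ and $r>r_+$. Then
\[
2\int e^{-i\om v}\Psi\,d\om=-\int e^{-i\om v}\,\delta\Psi\,d\om .
\]
On $\{\nu\ge10h\}$ we use \eqref{diff}. On $\{\nu<10h\}$ we estimate the two terms of $\delta\Psi$ separately by \eqref{Psi}, except at frequencies with $|K_+|<\ep$. After summation in $m$, these contributions are $O(h^{1/2-2\eta})$, uniformly in $r$.

For each $m$, the excluded frequencies form an interval of length $O(\ep)$. We apply Cauchy--Schwarz, and use \eqref{inh1} for $\psi_a$ commuted with $T$, $Z$ and $\mathcal O$. Their total contribution is then $O(\ep^{1/2}\De(r)^{-1/2})$, which tends to zero as $a\to1$. Hence $|\psi|\les v^{-1/2+2\eta}$, uniformly for $1<r\le R$, and by continuity also for $r=1$.

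In the same way, the bound $\|\Psi\|\les_*\nu^{-\eta}$ and Fatou's lemma show that $\psi$ is square integrable on $\{r\le R\}$. Finally, $r\int_{\Sp}|\psi|^2\les\Ed[\psi]$ for $r\ge R$. Applying this and \eqref{bdd} to $\psi$, $T^2\psi$ and $\mathcal O\psi$, and using Sobolev embedding on $\Sp$, shows that $\psi$ is bounded there. \qed

\appendix
\section{Proof of Proposition \ref{sharp}}\label{app}

We use the following result of Sbierski \cite{Sb}. Let $\gamma$ be a null geodesic segment from $\Sigma_0$ to $\Sigma_{\tau_1}$, and let $N$ be a timelike vectorfield. Given a neighbourhood of $\gamma$, there are smooth solutions with data supported in it whose $N$-energy on $\Sigma_\tau$ inside the neighbourhood is arbitrarily close to $-g(N,\dot\gamma)$, uniformly for $0\le\tau\le\tau_1$. For a segment in $r>1$, we may take $N=N_1$ near $\gamma$.

Let $a=1$. Consider the equatorial null geodesics with energy $\om=1$ and angular momentum $m=2$, which lie at the superradiant threshold. For them $K=x(x+2)$, $\la=1$ and
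\[
r^4\dot r^2=V=x^2(x+1)(x+3),\qquad r^2\dot\tau=1+\frac{(r^2+1)K\pm2r\sqrt V}{x^2},
\]
where $\pm$ is the sign of $\dot r$. There are no turning points in $r>1$.

The ingoing geodesic satisfies $dr/d\tau\sim-x^2$ near the horizon. So it stays in $r>1$ for all $\tau$, and $-g(n,\dot\gamma)\sim\dot\tau\sim1/x\to\infty$. Hence the first ratio is unbounded.

Now start the outgoing geodesic on $\Sigma_0$ at a small value $x=x_0>0$. Initially $-g(N_1,\dot\gamma)=K/(r^2+1)\sim x_0$. The geodesic later crosses $\{5\le r\le6\}$, taking a time independent of $x_0$, and there $-g(N_1,\dot\gamma)\sim1$. Since $E^{(N_1)}\sim\Ed$, the other two ratios are at least $c/x_0$ for suitable solutions. \qed

\end{document}
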